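\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\begin{document}

\title{Soluble groups with polynomial index growth at each prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated, residually finite, virtually soluble group. We show that $G$ has finite rank as soon as, for each prime $p$ separately, the $p$-part of $|G/G^n|$ is polynomially bounded in $n$. At non-singular primes a subexponential bound is enough, and this is sharp.

These results strengthen a theorem of Pyber and Segal. The proof also establishes Segal's conjecture on upper $p$-ranks, and with it Lubotzky's conjecture that the subgroup growth of soluble groups has a gap.
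\end{abstract}

\section{Introduction}

Let $G$ be a finitely generated (fg) virtually soluble group. Each quotient $G/G^n$ is finite, and we write $i_p(n)$ for the order of its Sylow $p$-subgroups. We say that $G$ has \emph{local PIG} if for every prime $p$ there is a constant $\alpha_p$ with
\begin{equation}\label{local}
i_p(n)\le n^{\alpha_p}\qquad\text{for all }n\in\mathbb N .
\end{equation}
The numbers $\alpha_p$ may grow with $p$ as fast as one likes. Polynomial index growth (PIG) in the usual sense demands a single bound $|G/G^n|\le n^\alpha$; see [6], Chapter 12 for background. Pyber and Segal proved:

\begin{itemize}
\item \emph{a fg residually finite virtually soluble group with PIG has finite rank} ([10], Theorem 1.1).
\end{itemize}

\noindent Rank means Pr\"ufer rank. Their proof uses the uniform constant $\alpha$ to reduce, by finite group theory, to derived length three.

The difficulty of doing without uniformity is known from a related problem. The \emph{upper rank} of $G$ is the supremum of the ranks of its finite quotients, and the \emph{upper $p$-rank} $\mathrm{ur}_p(G)$ is the supremum of the ranks of their Sylow $p$-subgroups. By [7], Theorem 5.1, a finite group $Q$ of rank $r$ satisfies
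\begin{equation}\label{MS}
|Q|\le \exp(Q)^{r(3+\log_2 r)},
\end{equation}
so (\ref{local}) holds whenever $\mathrm{ur}_p(G)$ is finite. Segal [12] conjectured that a fg soluble group with every $\mathrm{ur}_p(G)$ finite has finite upper rank. His 2021 survey [15] records this as open, the best result being:

\begin{itemize}
\item \emph{the conjecture holds for nilpotent-by-abelian-by-polycyclic groups} ([10], Corollary 3.3).
\end{itemize}

Our first theorem contains both of these results.

\begin{theorem}\label{main}
A fg residually finite virtually soluble group has local PIG if and only if it has finite rank.
\end{theorem}

The hypothesis can be weakened further. A group is \emph{minimax} if it has a finite subnormal series with finite, cyclic or quasicyclic factors. Its \emph{spectrum} is the finite set of primes $p$ for which $C_{p^\infty}$ occurs as a factor. Call $p$ \emph{singular} for $G$ if it lies in the spectrum of some residually finite minimax quotient of $G$.

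\begin{theorem}\label{subexp}
Let $G$ be a fg residually finite virtually soluble group. Suppose that (\ref{local}) holds for each singular prime $p$, and that $\log i_p(n)=o(n)$ for each of the other primes. Then $G$ has finite rank.
\end{theorem}

\noindent Here $o(n)$ cannot be replaced by $O(n)$ (Section \ref{exsec}). Both theorems come from the following dichotomy.

\begin{theorem}\label{dich}
Let $G$ be a fg virtually soluble group of infinite upper rank. Then for some prime $p$, at least one of the following holds:\newline
\emph{(a)} a subgroup of finite index in $G$ has pro-$p$ completion of infinite rank;\newline
\emph{(b)} $G$ has a residually finite quotient that is an extension of an infinite elementary abelian $p$-group by a residually finite minimax group with $p$ in its spectrum.
\end{theorem}

The theorem of Pyber and Segal is not needed for Theorem \ref{dich}, but we use it to exclude case (b) in Theorems \ref{main} and \ref{subexp}. That is why a polynomial bound is still required at singular primes, and we leave open the question:

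\begin{itemize}
\item \emph{Does $\log i_p(n)=o(n)$ suffice at the singular primes too?}
\end{itemize}

\textbf{Applications to upper rank and subgroup growth}

\medskip

In either case of Theorem \ref{dich}, $\mathrm{ur}_p(G)$ is infinite. So Segal's conjecture is true:

\begin{corollary}\label{conjA}
Let $G$ be a fg virtually soluble group. If $\mathrm{ur}_p(G)$ is finite for every prime $p$, then $G$ has finite upper rank.
\end{corollary}

Segal showed ([14], Proposition 5.1; see [15]) that his conjecture has the following consequence, which confirms the gap predicted by Lubotzky. Growth types are defined in [6].

\begin{corollary}
No fg soluble group has subgroup growth of type strictly between polynomial and $n^{\log n}$.
\end{corollary}

\textbf{Further results}

\medskip

Say that $G$ satisfies $\mathcal A$ if, for every prime $p$, every subgroup of finite index in $G$ has pro-$p$ completion of finite rank. The substance of Theorem \ref{dich} is

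\begin{proposition}\label{nonsing}
Let $G$ be a fg group satisfying $\mathcal A$. Let $A$ be an abelian normal subgroup such that $G/A$ is residually finite and minimax, with spectrum $\pi$. Then the finite $G$-module quotients of $A$ of $\pi'$-order have bounded rank.
\end{proposition}

The group ring of $G/A$ need not be Noetherian. Moreover Hall's generic freeness fails for minimax groups, as Kropholler and Lorensen observed (see [15]). Our substitute says that finite modules cannot detect the failure of the maximal condition.

\begin{theorem}\label{chain}
Let $N$ be a nilpotent minimax group with spectrum contained in a finite set of primes $\pi$, and let $k=\mathbb Z[1/p:p\in\pi]$. In any ascending chain of right ideals of $kN$, all but finitely many factors have no non-zero finite $kN$-module section.
\end{theorem}

For abelian $N$, finiteness theorems of this kind are due to Segal [13]. For non-abelian $N$ the closest work is Tushev's [16], [18]. He showed that a faithful irreducible representation of a torsion-free minimax group of class two, over a fg field whose characteristic is outside the spectrum, is induced from a representation with fg image. His paper [17] treats induction from primitive representations for fg nilpotent groups. Section \ref{chainsec} pursues the same alternative (induced, or finitely generated) in arbitrary class, using a determinant constructed in Section \ref{fgsec}. The study of modules with no induced submodules through their stabilizers goes back to Brookes and Groves [1], [2]. The Rees ring argument of Section \ref{esssec} is adapted from Roseblade [11].

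\bigskip

\textbf{Deduction of Theorems \ref{main}--\ref{dich}}

\medskip

We use two known facts throughout. A fg residually finite group of finite upper rank is virtually soluble and minimax ([7], Theorem A, with [5], Chapter 5). Residually finite minimax groups have finite rank, are virtually torsion-free and virtually nilpotent-by-abelian, and form an extension-closed class ([5], Chapter 5).

Let $G$ be as in Theorem \ref{dich}, and suppose that (a) fails for every $p$. Then $G$ and its quotients satisfy $\mathcal A$. Let $G_0$ be a soluble normal subgroup of finite index, and let $G_j$ be the closure of $G_0^{(j)}$ in the profinite topology. Take $j$ maximal such that $\Gamma=G/G_j$ has finite upper rank. Then $\Gamma$ is residually finite and minimax, and the abelian group $A=G_j/G_{j+1}$ has finite $G$-module quotients of unbounded rank.

By Proposition \ref{nonsing}, for some $p$ in the spectrum of $\Gamma$ there are finite elementary abelian $p$-quotients $A/C$ of unbounded order. Each group $(G/G_{j+1})/C$ is residually finite. Factoring out the intersection of these $C$ gives (b), and proves Theorem \ref{dich}.

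Now let $G$ be as in Theorem \ref{subexp}, and suppose it has infinite rank, so that Theorem \ref{dich} applies.

In case (a), let $P$ be the completion in question, of a subgroup containing $G^m$ say. Lazard's criterion ([4], Theorem 11.4) states that a fg pro-$p$ group has finite rank if two consecutive dimension subgroups coincide. So $D_n(P)>D_{n+1}(P)$ for all $n$. As $P^{p^j}\le D_{p^j}(P)$, we get
\[
i_p(mp^j)\ge p^{\,p^j-1}\qquad\text{for all }j,
\]
contrary to hypothesis.

In case (b), $p$ is singular. If $E$ is the given quotient and $\Gamma$ its minimax image, then $|E/E^n|\le i_p(n)\,|\Gamma/\Gamma^n|$. By (\ref{local}) and (\ref{MS}), $E$ has PIG. This contradicts [10], Theorem 1.1, since $E$ has infinite rank.

Theorem \ref{subexp} follows, and together with (\ref{MS}) it gives Theorem \ref{main}.

\section{Almost Noetherian modules\label{ansec}}

From now on $\pi$ is a finite set of primes and $k=\mathbb Z[1/p:p\in\pi]$. The group $N$ is nilpotent and minimax, with spectrum in $\pi$. Modules are right modules, $\le_f$ denotes finite index, and $U\!\uparrow^N$ is an induced module.

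A $kN$-module is \emph{null} if it has no non-zero finite section. This property is preserved by submodules, quotients, extensions, directed unions, and twisting by automorphisms of $N$.

\begin{lemma}\label{null}
\emph{(i)} If $H\le N$ and $X$ is a null $kH$-module, then $X\!\uparrow^N$ is null.\newline
\emph{(ii)} If $C\vartriangleleft N$ is a divisible abelian $\pi$-group, then the functor $X\mapsto X_C=X/X(C-1)$ is exact on $kN$-modules, and $X(C-1)$ is null.
\end{lemma}

\begin{proof}
(i) As $H$ is subnormal, we may assume it is normal. Then $X\!\uparrow^N$ is a direct sum of twists of $X$, so it is null even as a $kH$-module.

(ii) The functor is exact because $C$ is a union of finite groups whose orders are units in $k$. It therefore vanishes on all sections of $X(C-1)$. But $C$ acts trivially on any finite module.
\end{proof}

Let $R$ be a ring containing $kN$. An $R$-module is \emph{almost fg} if it has a fg submodule with null quotient, where `null' always refers to the action of $kN$. It is \emph{almost Noetherian} if all its submodules are almost fg. Equivalently, every ascending chain of submodules has only finitely many non-null factors.

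The latter property passes to submodules, quotients and extensions. An almost Noetherian module that is a union of finite submodules is finite. We call $R$ almost Noetherian if $R_R$ is; thus Theorem \ref{chain} says that $kN$ is almost Noetherian. Hilbert's basis theorem carries over with its usual proof.

\begin{lemma}\label{hilbert}
Let $R$ be almost Noetherian. Let $S$ be a ring generated over $R$ either by an element $t$ centralizing $R$, or by $t^{\pm1}$ where $t$ is a unit normalizing both $R$ and $N$. Then $S$ is almost Noetherian.
\end{lemma}

\begin{proof}
$S$ is an image of $R[t;\sigma]$ or $R[t^{\pm1};\sigma]$, where $\sigma$ preserves $N$. A right ideal $I$ of the second ring is the union of the $(I\cap R[t;\sigma])t^{-n}$, so it is enough to treat the first.

For a right ideal $J$ of $R$, let $\overline J/J$ be the largest null $R$-submodule of $R/J$. The right ideals $\overline J$ satisfy the maximal condition. Given an ascending chain $(I_j)$ in $R[t;\sigma]$, let $J(j,n)$ be the right ideal of coefficients of $t^n$ in elements of $I_j$ of degree at most $n$. It increases with both $j$ and $n$. Hence for large $j$ we have $\overline{J(j+1,n)}=\overline{J(j,n)}$ for all $n$ simultaneously. The degree filtration of $I_{j+1}/I_j$ then has null factors.
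\end{proof}

\section{Finitely generated nilpotent groups\label{fgsec}}

In this section $L$ is a fg torsion-free nilpotent group and $K$ is a field.

\subsection{Critical modules}

The rings $kL$ and $KL$ are Noetherian, and \emph{dimension} will mean Krull dimension. Fix an ordinal $\alpha$. A module is \emph{small} if its fg submodules have dimension less than $\alpha$. It is \emph{pure} if its non-zero fg submodules have dimension exactly $\alpha$. A fg module of dimension $\alpha$ is \emph{critical} if its proper quotients are small. The value of $\alpha$ will always be the dimension of the critical modules under discussion.

The words \emph{generic} and \emph{length} refer to the quotient of the module category by the small modules, in which critical modules become simple. Concretely, a generic map $X\to Y$ between pure modules is represented by a homomorphism $X_0\to Y$ with $X/X_0$ small, and it has a unique representative with largest domain.

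We need the following standard facts ([8], Chapter 6 and \S10.1).

\begin{itemize}
\item \emph{Every non-zero module contains a critical submodule. Non-zero submodules of a critical module are critical of the same dimension.}
\item \emph{Restriction to a subgroup of finite index preserves the dimension of a fg module. Hence so does induction from such a subgroup.}
\end{itemize}

\noindent It follows that Clifford's theorem holds generically. Namely, let $W$ be critical and $L_1\vartriangleleft_f L$. Then $W$ is pure over $L_1$, and is generically the sum of the translates of one critical $L_1$-submodule. So it is generically semisimple over $L_1$, and it contains a non-zero module induced from the stabilizer of a homogeneous component.

\begin{lemma}\label{two}
Let $H_1\vartriangleleft H=H_1\langle y\rangle\le L$ with $H/H_1$ infinite. Every non-zero $KH$-module contains a critical $KH_1$-submodule $U$ such that $V=\sum_{i\in\mathbb Z} Uy^i$ is pure over $H_1$ and one of the following holds:\newline
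\emph{(I)} the sum is direct;\newline
\emph{(II)} $V$ has finite length over $H_1$, and every proper $KH$-quotient of $V$ is small over $H_1$.
\end{lemma}

\begin{proof}
Consider the critical $KH_1$-submodules $U$ of least dimension; for these $V$ is pure. Suppose that (I) holds for none of them. A relation $u_0+u_1y+\dots+u_ny^n=0$ with $u_0,u_n\neq0$ shows that each $Uy^i$ lies generically in the sum of its $n$ predecessors, and also in the sum of its $n$ successors. So $V$ has finite length. Choosing $U$ to minimize this length gives (II).
\end{proof}

\subsection{A determinant}

Put $T=\mathrm{Hom}(L,K^*)$. The direct product $L\times T$ acts on the algebra $KL$ by
\[
g^{(a,\chi)}=\chi(g)g^a\qquad(g\in L).
\]
Let $H\vartriangleleft L$ and let $V$ be a critical $KH$-module. Consider pairs consisting of a \emph{type} $\sigma\in L\times T$ and an additive bijection $\theta$ between non-zero submodules of $V$ such that
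\[
(vr)\theta=(v\theta)r^\sigma\qquad(r\in KH).
\]
Identify two pairs of the same type if their maps agree on a non-zero submodule. We obtain a group $\mathcal G(V)$, which is unchanged when $V$ is replaced by a non-zero submodule.

Write $\theta\mapsto\chi_\theta$ for the projection $\mathcal G(V)\to T$, and $\mathcal G^0(V)$ for its kernel. The scalars $K^*$ form a central subgroup. Each $h\in H$ acts as an element of $\mathcal G^0(V)$ of type $(h,1)$, and if $\theta$ has type $(a,\chi)$ then
\begin{equation}\label{conj}
\theta^{-1}h\theta=\chi(h)h^a .
\end{equation}

\begin{proposition}\label{det}
There exist a fg subgroup $\Lambda\le K^*$, an integer $e\ge1$ and a homomorphism $\delta:\mathcal G^0(V)\to K^*/\Lambda$ such that\newline
\emph{(a)} $\delta(c)=c^e\Lambda$ for $c\in K^*$, and $\delta(H)=1$;\newline
\emph{(b)} for each $x\in\mathcal G^0(V)$ there exists $h\in H$ with
\[
\delta(x^\theta)=\delta(x)\chi_\theta(h)\qquad\text{for all }\theta\in\mathcal G(V).
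\]
\end{proposition}

\begin{proof}
We use induction on the Hirsch length of $H$. If $H=1$ then $\mathcal G(V)=K^*\times L\times T$, and we take $\delta$ to be the projection to $K^*$.

Otherwise $H/[H,L]$ is infinite. Choose any $H_1$ with $[H,L]\le H_1<H$ and $H/H_1$ infinite cyclic, generated by the image of $y$. We may assume that $V$ and $U$ are as in Lemma \ref{two}. By induction we have a homomorphism $\delta_U$ for $U$, with exponent $e$.

\medskip

\textbf{Case (I).} Put $V_n=\bigoplus_{i\le n}Uy^i$, and for $v\ne0$ let $\deg v$ be the least $n$ with $v\in V_n$. Let $R=\sum_{i\le0}KH_1y^i$, a subring invariant under $L\times T$. Lengths are taken over $H_1$.

We first show that $P/Py^{-1}$ has length $1$ for every non-zero $R$-submodule $P$ of $V_n$. Apply negative powers of $y$ to a non-zero element of $P$ and look at lowest components. This shows that, for all sufficiently negative $i$, $Uy^i$ lies generically in $P+\sum_{i<j\le n}Uy^j$. So $V_n/P$ has finite length, equal to that of $V_{n-1}/Py^{-1}$. As $V_n/V_{n-1}$ has length $1$, the assertion follows.

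Let $v,w$ be non-zero elements of the domain of $\theta\in\mathcal G(V)$, with $\deg w\le\deg v=n$. Suppose that $m=\deg w\theta>\deg v\theta$, and put $P=vR+wR$. In the chain
\[
Py^{-1}\le Py^{-1}+vR\le P,
\]
the first factor maps non-trivially to $V_n/V_{n-1}$, and $\theta$ maps the second non-trivially to $V_m/V_{m-1}$. So both have positive length, which is impossible. Thus $\deg w\theta\le\deg v\theta$.

In particular $\deg v\theta$ depends only on $\deg v$. Since $y^\sigma\in K^*H_1y$ for every type $\sigma$, the difference $\deg v\theta-\deg v$ is constant. Hence $\theta$ induces a map $\mathrm{gr}\,\theta$ on leading components, which is a homogeneous element of $\mathcal G(V)$ of the same type. The map $\mathrm{gr}$ is an endomorphism of $\mathcal G(V)$ fixing $K^*H$ pointwise.

Restriction to $U$ identifies the homogeneous elements of degree zero with $\mathcal G(U)$. So $\mathrm{gr}$ maps $\mathcal G(V)$ into $\mathcal G(U)\langle y\rangle$, and $\mathcal G^0(V)$ into $\mathcal G^0(U)H$. In the last group $H$ is normal and meets $\mathcal G^0(U)$ in $H_1$. Thus $\delta_U$ extends to it with $\delta_U(H)=1$.

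Put $\delta=\delta_U\circ\mathrm{gr}$; then (a) is clear. For (b), write $\mathrm{gr}\,x=x_1y^i$ and $\mathrm{gr}\,\theta=\theta_1y^j$, and let $h_1\in H_1$ be the element that (b) provides for $x_1$. By (\ref{conj}),
\[
\delta(x^\theta)=\delta_U(x_1^{\theta_1})\,\delta_U\big((y^i)^{\theta_1}\big)=\delta(x)\,\chi_\theta(h_1y^{ie}).
\]

\medskip

\textbf{Case (II).} Now $V$ is generically semisimple of finite length over $H_1$, and $\mathcal G(V)$ acts on it by generic semilinear automorphisms. Let $\mathcal S$ be the stabilizer of the homogeneous component containing $U$, and identify this component with $U^m$. Since $H$ permutes the components transitively, $\mathcal G(V)=\mathcal SH$, and $\mathcal S^0=\mathcal S\cap\mathcal G^0(V)$ has finite index $t$ in $\mathcal G^0(V)$.

Let $D$ be the division ring of generic endomorphisms of $U$, so that $D^*$ consists of the elements of $\mathcal G(U)$ of trivial type. Each $s\in\mathcal S$ acts on $U^m$ as $gu$, where $g\in\mathrm{GL}_m(D)$, and $u\in\mathcal G(U)$ has the type of $s$ and acts diagonally. Using the Dieudonn\'e determinant, define
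\[
\mathrm{Det}:\mathrm{GL}_m(D)\,\mathcal G^0(U)\to\mathcal G^0(U)^{\rm ab},\qquad gu\mapsto\det(g)u^m .
\]
This is well defined because $\det(d1_m)=d^m$. It is a homomorphism because $\det$ commutes with automorphisms of $D$. For the same reason,
\[
\mathrm{Det}(x^s)=\mathrm{Det}(x)^u\qquad(x\in\mathcal S^0,\ s=gu\in\mathcal S).
\]

Let $\mathrm{Ver}:\mathcal G^0(V)\to(\mathcal S^0)^{\rm ab}$ be the transfer, which commutes with conjugation by $\mathcal S$. Put $\delta=\delta_U\circ\mathrm{Det}\circ\mathrm{Ver}$, and enlarge $\Lambda$ so as to kill the fg group $\delta(H)$. Then (a) holds with exponent $tme$.

Let $x_1\in\mathcal G^0(U)$ represent $\mathrm{Det}(\mathrm{Ver}(x))$, and let $h_1\in H_1$ be the element that (b) provides for $x_1$. If $\theta\in sH$ with $s=gu\in\mathcal S$, then
\[
\delta(x^\theta)=\delta(x^s)=\delta_U(x_1^u)=\delta(x)\chi_\theta(h_1).
\]
So (b) holds, and in this case we have $h\in H_1$.
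\end{proof}

For a $KL$-module $W$ and $\chi\in T$, the \emph{twist} $W^\chi$ is the space $W$ with $g\in L$ acting as $\chi(g)g$. If $W$ is critical, put
\[
T(W)=\{\chi\in T\mid W^\chi\text{ is generically isomorphic to }W\}.
\]
We call an $L$-module \emph{impervious} if it has no non-zero submodule induced from a normal subgroup $H_1$ with $L/H_1$ infinite cyclic.

\begin{corollary}\label{TW}
If $W$ is critical and impervious, then the group $T(W)$ is finitely generated.
\end{corollary}

\begin{proof}
Let $L^*$ be the set of $g\in L$ for which the group $\{\chi(g)\mid\chi\in T(W)\}$ is fg. This is a subgroup containing $L'$. If it has infinite index, it lies in some $H_1\vartriangleleft L=H_1\langle y\rangle$ with $L/H_1$ infinite.

Run the preceding proof with $H=L$ and this $H_1$. Case (II) must occur, so (b) holds for $x=y$ with some $h\in H_1$. For each $\chi\in T(W)$ there exists $\theta\in\mathcal G(W)$ of type $(1,\chi)$, and $y^\theta=\chi(y)y$. Hence $\chi(y^eh^{-1})\in\Lambda$. So $y^eh^{-1}\in L^*\le H_1$, a contradiction.

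Thus $L^*\le_f L$. Restriction to $L^*$ maps $T(W)$ onto a fg group, with finite kernel.
\end{proof}

\subsection{Subgroups of finite index}

A subgroup has \emph{$\pi$-index} if its index is a finite $\pi$-number. Let $T_{\rm tor}$ denote the group of characters of finite order.

\begin{proposition}\label{rigid}
Let $K$ be algebraically closed, with characteristic not in $\pi$. Let $W$ be a critical $KL$-module that is impervious for every subgroup of $\pi$-index. After replacing $L$ by a subgroup of $\pi$-index, and $W$ by a critical submodule for that subgroup, the following hold for every $L_1\le L$ of $\pi$-index:\newline
\emph{(a)} $W$ is critical over $L_1$;\newline
\emph{(b)} if $\chi\in T$ and $W^\chi$ is generically isomorphic to $W$ over $L_1$, then $\chi\in T(W)T_{\rm tor}$.
\end{proposition}

\begin{proof}
Write $\tau(W)$ for the order of $T(W)\cap T_{\rm tor}$, which is finite by Corollary \ref{TW}. Since $L$ is fg and nilpotent, a bound for $|L:IL'|$ gives a bound for $|L:I|$, for subgroups $I\le L$.

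\medskip

\textbf{Step 1.} Suppose that $W$ contains $U\!\uparrow_I^L\ne0$, where $I$ has $\pi$-index. For each character $\chi$ of $L/IL'$, the map $ug\mapsto\chi(g)ug$ shows that $\chi\in T(W)$. So $|L:IL'|\le\tau(W)$. We may therefore choose $I$ of largest possible index, take $U$ critical, and replace $(L,W)$ by $(I,U)$.

By Clifford's theorem, $W$ is now generically homogeneous over each normal subgroup $L_1$ of $\pi$-index. So the ring $\mathcal E(L_1)$ of its generic $KL_1$-endomorphisms is simple Artinian. The group $L/L_1$ acts on this ring by conjugation, and the fixed ring of a normal subgroup $L_2/L_1$ is $\mathcal E(L_2)$.

\medskip

\textbf{Step 2.} \emph{The image $Q$ of $L$ in $\mathrm{Aut}\,\mathcal E(L_1)$ has order bounded independently of $L_1$.}

Write $\mathcal E=\mathcal E(L_1)$. Let $C\le Z(Q)$ have prime order $\ell$, with preimage $L_2$ in $L$. We claim that $Q/C$ acts faithfully on $\mathcal E^C=\mathcal E(L_2)$.

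Some non-trivial character of $C$ has a non-zero eigenspace in $\mathcal E$. This eigenspace consists of the generic $L_2$-maps from $W$ to a twist of $W$ by a character of $L_2$. These two modules are homogeneous of the same length, so the eigenspace contains a unit $\theta$. Thus
\[
\mathcal E=\bigoplus_{0\le i<\ell}\mathcal E^C\theta^i .
\]
Suppose that $g\in Q$ fixes $\mathcal E^C$ pointwise, and write $\theta^g=a\theta$ with $a\in\mathcal E^C$. Since $g$ fixes $\theta b\theta^{-1}$ for every $b\in\mathcal E^C$, the element $a$ lies in the centre of $\mathcal E^C$, a field containing $K$. It has finite order, so $a\in K$. As $\theta^\ell\in\mathcal E^C$, we have $a^\ell=1$. Hence $g$ acts like an element of $C$, proving the claim.

Applying the claim repeatedly, we find that $Q/Q'$ acts faithfully on $\mathcal E^{Q'}$. The characters that occur in this action generate the dual of $Q/Q'$, and they belong to $T(W)$. So $|Q/Q'|\le\tau(W)$, which bounds $|Q|$.

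\medskip

\textbf{Conclusion.} Choose $L_1$ with $|Q|$ maximal. The kernel $L_0$ of $L\to Q$ then acts trivially on all the rings $\mathcal E(L_2)$. A critical $KL_0$-submodule $W_0$ of $W$ is generically a direct summand, so $L_0$ acts trivially on the corresponding rings for $W_0$.

Replace $(L,W)$ by $(L_0,W_0)$. Now every $\mathcal E(L_1)$ equals the division ring $D=\mathcal E(L)$. It is enough to prove (a) and (b) for normal $L_1$, and (a) follows from generic semisimplicity.

For (b), let $\theta:W\to W^\chi$ be a generic $L_1$-isomorphism. The generic $L_1$-maps $W\to W^\chi$ form the bimodule $D\theta=\theta D$, on which $L/L_1$ acts by bimodule automorphisms. So it acts through a homomorphism $\eta:L/L_1\to Z(D)^*$. The values of $\eta$ are roots of unity and so lie in $K$. Then $\chi\eta^{-1}\in T(W)$.
\end{proof}

\section{Proof of Theorem \ref{chain}\label{chainsec}}

We argue by induction on the number of infinite factors in a minimax series of $N$. This number drops on passing to a subgroup of infinite index, or to the quotient by an infinite normal subgroup.

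If the torsion subgroup of $N$ is infinite, then $N$ has a divisible abelian normal $\pi$-subgroup $C\neq1$, and Lemma \ref{null}(ii) reduces the theorem to the case of $N/C$. Otherwise $N$ has a torsion-free subgroup of finite index, and it is enough to treat that subgroup. So let $N$ be torsion-free, and suppose that $kN$ is not almost Noetherian. In particular $N$ is not fg.

A \emph{lattice} in $N$ is a fg subgroup $L$ such that each $g\in N$ satisfies $g^n\in L$ for some $\pi$-number $n$. Every finite subset of $N$ lies in a lattice. Conjugates of lattices are lattices, and the intersection of two lattices has $\pi$-index in both.

\subsection{Wild modules}

Call a non-zero $kN$-module \emph{wild} if no non-zero element has almost fg annihilator. Such a module is supplied by I. S. Cohen's maximal counterexample argument.

\begin{lemma}
Wild modules exist. Direct sums and non-zero submodules of wild modules are wild.
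\end{lemma}

\begin{proof}
Put $R=kN$. By Zorn's lemma there is a right ideal $I$ maximal among those that are not almost fg. Let $a\notin I$, and let $C$ be the annihilator of $a+I$. By maximality there is a fg $I_0\le I$ such that $(I+aR)/(I_0+aR)$ is null. Since $I\cap(I_0+aR)=I_0+aC$, the module $I/(I_0+aC)$ is null. So $C$ is not almost fg. Thus $R/I$ is wild.

Next, suppose that an element $v$ of some module has almost fg annihilator $J$. Then so does $vr$, for each $r\in R$. Indeed, take a fg $J_0\le J$ with $J/J_0$ null. The right ideal $\{x\mid rx\in J_0\}$ is fg, because $r$ and generators of $J_0$ lie in a Noetherian subring $kL$ over which $R$ is free. The quotient of $\mathrm{ann}(vr)$ by this right ideal embeds in $J/J_0$.

If $v\ne0$ lies in a direct sum, choose $vr\neq0$ with minimal support. It has the same annihilator as each of its non-zero coordinates. This deals with direct sums, and the claim for submodules is trivial.
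\end{proof}

\begin{lemma}\label{wild}
Let $M$ be wild and let $H\le N$ have infinite index. Then\newline
\emph{(i)} no non-zero submodule of $M$ is induced from $H$;\newline
\emph{(ii)} $M$ has no non-zero null $kH$-submodule;\newline
\emph{(iii)} no central element $z\neq1$ of $N$ fixes a non-zero element of $M$;\newline
\emph{(iv)} $M$ is impervious for every lattice $L$.
\end{lemma}

\begin{proof}
Let $0\ne u\in M$. By induction, $\mathrm{ann}_{kH}(u)/I_0$ is null for some fg right ideal $I_0$ of $kH$. If $u\,kN=(u\,kH)\!\uparrow^N$, then $\mathrm{ann}_{kN}(u)/I_0kN$ is null by Lemma \ref{null}(i). If $u\,kH$ is null, then even $kN/I_0kN$ is null. This proves (i) and (ii). If $uz=u$, then $\mathrm{ann}_{kN}(u)/(z-1)kN$ is a right ideal of $k(N/\langle z\rangle)$, hence almost fg by induction. This proves (iii).

(iv) Suppose that $H_0\vartriangleleft L=H_0\langle x_0\rangle$ with $L/H_0$ infinite, and that $\sum_i Vx_0^i$ is direct for some non-zero $kH_0$-submodule $V$. We may take $V$ critical. Extend $L\to L/H_0\cong\mathbb Z$ to a homomorphism $\phi:N\to\mathbb Q$ with $\phi(x_0)=1$, and put
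\[
H=\ker\phi,\qquad B=\sum_{\phi(g)<0}Vg .
\]
Then $H_0$ is a lattice in $H$, and $B$ is a $kH$-submodule. We claim that $V\cap B\ne0$.

Let $X=V\!\uparrow^H$, and let $X'$ be the preimage of $B$ under the natural map $X\to M$. By induction $X'$ is almost fg. So there is a lattice $H_1\ge H_0$ of $H$ such that $X'/X_1'kH$ is null, where $X_1=V\!\uparrow^{H_1}$ and $X_1'=X'\cap X_1$.

Suppose that $Y\ne0$ is a $kH_1$-submodule of $X_1$ with $Y\cap X_1'=0$. Then $YkH\cap X_1'kH=0$, so $YkH\cap X'$ is null. The image $U$ of $YkH$ in $M$ is non-zero because $Y\not\le X'$, and $U\cap B=0$ by (ii). It follows that the sum of the $Ug$, over the cosets $Hg$, is direct: translate any relation so that the largest value of $\phi$ occurring is $0$. This contradicts (i). Hence $X_1'$ is essential in $X_1$ over $H_1$.

It is then essential over $H_0$ as well, by a familiar form of Maschke's theorem. To see this we may suppose, by subnormality, that $H_0\vartriangleleft H_1$. Choose a $kH_0$-submodule $Y$ with $X_1'\oplus Y$ essential. The intersection of the $H_1$-translates of $X_1'\oplus Y$ is an $H_0$-essential $kH_1$-submodule. It has $X_1'$ as a direct summand over $H_0$, hence over $H_1$, and so it equals $X_1'$.

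Thus $V\cap X'\neq0$, and there exists $0\ne v\in V\cap B$ as claimed. Choose a lattice $L_2\ge L$ containing the group elements needed to express $v$ as an element of $B$. Put $H_2=H\cap L_2$ and $V_2=VkH_2$, and write $L_2=H_2\langle x\rangle$ with $\phi(x)>0$. Then $V_2/v\,kH_2$ is small, and
\[
v\,kH_2\le V_2x^{-1}+\dots+V_2x^{-n}
\]
for some $n$. So $\sum_{i\ge0}V_2x^i$ has finite length over $H_2$, and hence over $H_0$. But it contains $\bigoplus_{i\ge0}Vx_0^i$, a contradiction.
\end{proof}

\subsection{The centre}

Let $\mu$ denote the group of all roots of unity in an algebraic closure of the field at hand. The next lemma is standard Kummer theory.

\begin{lemma}\label{kummer}
Let $F_0$ be a fg field with characteristic not in $\pi$. Let $Y$ be a torsion-free subgroup of finite rank in $F_0(\mu)^*$ such that $YF_0^*/F_0^*$ is a $\pi$-group. Then $Y$ is fg.
\end{lemma}

\begin{proof}
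The group $\mu\cap F_0$ has finite order $w$, and $F_0^*\mu/\mu$ is free abelian. So it suffices to show that $c^w\in F_0^*\mu$ for each $c\in Y$.

Let $c^n\in F_0$ with $n$ a $\pi$-number. Each $\sigma$ in the abelian group $\mathrm{Gal}(F_0(\mu)/F_0)$ raises the $n$th roots of unity to some power $a_\sigma\in\mathbb Z$. For all $\sigma$ and $\rho$ in this group,
\[
(c^{\sigma-a_\sigma})^{\rho-1}=(c^{\rho-1})^{\sigma-a_\sigma}=1 .
\]
So $c^{\sigma-a_\sigma}\in F_0$, whence $c^{a_\sigma-1}\in F_0^*\mu$. The greatest common divisor of $n$ and all the $a_\sigma-1$ divides $w$, and the result follows.
\end{proof}

Write $Z$ for the centre of $N$.

\begin{lemma}\label{field}
There exist fields $F_1\le F$ with characteristic not in $\pi$, an embedding $Z\le F^*$, and a fg subgroup $Y\le Z\cap F_1^*$, such that\newline
\emph{(i)} a transversal to $Y$ in $Z$ is a basis of $F$ over $F_1$;\newline
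\emph{(ii)} some $FN$-module $M$, on which each $z\in Z$ acts as the scalar $z$, is wild over $kN$.
\end{lemma}

\begin{proof}
Let $M$ be wild and let $Z_0$ be a lattice in $Z$. Take $P$ maximal among the annihilators in $kZ_0$ of non-zero elements of $M$, and replace $M$ by $\mathrm{ann}_M(P)$. Now $M$ is torsion-free over the domain $kZ_0/P$, with field of fractions $F_0$ say. By Lemma \ref{wild}(iii), $Z_0$ embeds in $F_0^*$.

Localization leaves the annihilators of elements unchanged, and a field extension produces a direct sum of copies. So we may suppose that $M$ is an $F_1N$-module, where $F_1=F_0(\mu)$.

Extend the embedding of $Z_0$ to a homomorphism $\iota:Z\to\overline{F_0}^{\,*}$. It is injective, since $Z$ is torsion-free and $Z/Z_0$ is periodic. The group $Y=\iota^{-1}(F_1^*)$ does not depend on the extension chosen, and it is fg by Lemma \ref{kummer}. The operators $z\iota(z)^{-1}$ define an action of the finite $\pi$-group $Y/Z_0$ on $M$. Pass to a non-zero eigenspace, and multiply $\iota$ by an extension of the corresponding character to $Z/Z_0$. Then $Y$ acts through $\iota$.

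Put $F=F_1(\iota Z)$. The elements of a transversal to $Y$ in $Z$ map to eigenvectors of $\mathrm{Gal}(F/F_1)$ with distinct characters, so their images form a basis of $F$. Hence $F\cong F_1Z/(z-\iota(z):z\in Y)$, and this ring acts on $M$.
\end{proof}

\subsection{The contradiction}

Let $F$ and $M$ be as in Lemma \ref{field}.

\medskip

\textbf{Step 1.} \emph{$N/Z$ is finitely generated.}

Let $K$ be an algebraic closure of $F$. In the wild module $M\otimes_FK$, choose a critical $KL$-submodule $W$ of least dimension, where $L$ is a lattice. By Lemma \ref{wild}(iv), we may assume that $L$ and $W$ satisfy the conclusions of Proposition \ref{rigid}. Then $WKN$ is pure over every lattice, and each translate $Wg$ is critical over every lattice contained in $L^g$.

Write $g\sim g'$ if $Wg$ and $Wg'$ are generically isomorphic over some lattice. This equivalence relation on $N$ is invariant under right multiplication, so its classes are the right cosets of a subgroup $S\ge Z$.

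Given finitely many translates of $W$, choose a lattice so small that the equivalent ones among them are generically isomorphic over it. Their partial sums over distinct classes have no generic composition factor in common, so by purity they are independent. Thus $WKN=(WKS)\!\uparrow^N$, and Lemma \ref{wild}(i) gives $S\le_fN$.

Let $Z_i$ denote the $i$th centre of $N$, for $i\geq1$. For $g\in Z_2$ define $\chi_g:L\to Z\le K^*$ by $\chi_g(y)=[g,y]$. Then $Wg\cong W^{\chi_g}$. The homomorphism $g\mapsto\chi_g$ has torsion-free image, and its kernel is $Z$ because centralizers in $N$ are isolated. By Proposition \ref{rigid}(b), it embeds $(Z_2\cap S)/Z$ in $T(W)T_{\rm tor}/T_{\rm tor}$, which is fg by Corollary \ref{TW}.

So $Z_2/Z$ is fg. For $i\ge2$, commutation embeds $Z_{i+1}/Z_i$ in $\mathrm{Hom}(L,Z_i/Z_{i-1})$, and Step 1 follows.

\medskip

\textbf{Step 2.} We now have $N=LZ$ for some lattice $L$. Let $0\neq v\in M$. As $FL$ is Noetherian, $\mathrm{ann}_{FL}(v)$ is generated by elements of $F_2L$, where $F_2=F_1(Y_2)$ for some fg group $Y_2$ with $Y(L\cap Z)\le Y_2\le Z$. By Lemma \ref{field}(i),
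\[
vFL\cong F\otimes_{F_2}vF_2L=\bigoplus_{z}(vF_2L)z ,
\]
where $z$ runs over a transversal to $Y_2$ in $Z$. This is also a transversal to $LY_2$ in $N$. So the $kN$-module $vFL$ is induced from the fg subgroup $LY_2$.

By Lemma \ref{wild}(i), $LY_2$ has finite index, and $N$ is fg. This contradiction proves Theorem \ref{chain}.

\section{Essential extensions\label{esssec}}

In this section $N\vartriangleleft\Gamma$, with $\Gamma/N$ fg abelian. By Theorem \ref{chain} and Lemma \ref{hilbert}, $k\Gamma$ is almost Noetherian. We fix a prime $p\notin\pi$ and assume that
\begin{equation}\label{good}
\Gamma\text{ centralizes }N/N'N^p .
\end{equation}
Then $\Gamma$ centralizes $B/B^p$ for each lower central factor $B$ of $N$. A finite $\Gamma$-module is \emph{$p$-unipotent} if all its composition factors are the trivial module $\mathbb F_p$. Put $\mathfrak g=pk\Gamma+(\Gamma-1)k\Gamma$.

\begin{lemma}\label{AR}
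Let $M$ be an almost Noetherian $k\Gamma$-module in which $V=\mathrm{ann}_M(\mathfrak g)$ is essential. Then $M$ is finite and $p$-unipotent.
\end{lemma}

\begin{proof}
Recall that an almost Noetherian union of finite modules is finite. So $V$ is finite, and we may assume that $M$ is fg. If $N=1$, the Artin--Rees lemma gives $M\mathfrak g^n=0$ for some $n$, and we are done.

Otherwise we use induction on the class of $N$. Let $Z$ be the last non-trivial term of its lower central series, and choose a fg $Z_0\le Z$ with $Z/Z_0$ a divisible $\pi$-group. In $kZ$ consider the ideals
\[
\mathfrak a=(p,\,Z-1),\qquad\mathfrak a_0=(p,\,Z_0-1).
\]
The $kZ$-module $\mathfrak a/\mathfrak a_0$ is null by Lemma \ref{null}(ii). So is $\mathfrak a^n/\mathfrak a_0^n$, which has a finite filtration by sums of images of $\mathfrak a/\mathfrak a_0$.

Let $t$ be a central indeterminate. The ring $\bigoplus_n\mathfrak a_0^nkN\,t^n$ is generated over $kN$ by finitely many central elements, so it is almost Noetherian. By Lemma \ref{null}(i), the quotient of $\bigoplus_n\mathfrak a^nkN\,t^n$ by this subring is null, so the larger ring is almost Noetherian too. It is normalized by $\Gamma$, and Lemma \ref{hilbert} shows that $\bigoplus_n\mathfrak a^nk\Gamma\,t^n$ is almost Noetherian.

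The module $\bigoplus_nM\mathfrak a^nt^n$ is fg over the last ring. Since $V\mathfrak a=0$, the sums
\[
\bigoplus_{n\le j}(V\cap M\mathfrak a^n)t^n\qquad(j\ge0)
\]
form an ascending chain of submodules with finite factors. Hence for some $n$ we have $V\cap M\mathfrak a^n=0$, and so $M\mathfrak a^n=0$.

Put $M_i=\mathrm{ann}_M(\mathfrak a^i)$. The inductive hypothesis, applied to $\Gamma/Z$, shows that $M_1$ is finite and $p$-unipotent. Multiplication gives a $\Gamma$-embedding
\[
M_{i+1}/M_i\to\mathrm{Hom}(\mathfrak a/\mathfrak a^2,\,M_i/M_{i-1}).
\]
Here $\mathfrak a/\mathfrak a^2$ is an image of $\mathbb F_p\oplus Z/Z^p$, so it is finite with trivial action. The lemma follows.
\end{proof}

The next result turns information about finite quotients into information about submodules.

\begin{proposition}\label{fixed}
Suppose that $N$ is torsion-free, of Hirsch length $h$. Let $X$ be an almost Noetherian $k\Gamma$-module that maps onto $\mathbb F_p$. Suppose there are $c\in\mathbb N$ and $N_1\le_fN$, normal in $\Gamma$, such that $(N_1-1)^c$ kills every finite $p$-unipotent quotient of $X$. Then some subgroup of $N$ of Hirsch length $h$ fixes a non-zero element of $X$.
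\end{proposition}

\begin{proof}
We may assume $h\ge1$. Let $\mathcal U$ be the class of $k\Gamma$-modules in which the annihilator of $\mathfrak g$ is essential. By Lemma \ref{AR}, these are exactly the unions of finite $p$-unipotent modules. So $\mathcal U$ is closed under submodules, quotients and injective hulls.

Let $J$ be the injective hull of $\mathbb F_p$, and let $Y$ be the intersection of the kernels of all maps $X\to J$. By injectivity, $\mathrm{Hom}_\Gamma(Y,J)=0$. Every non-zero member of $\mathcal U$ contains $\mathbb F_p$, and so has a non-zero map to $J$. Hence $Y$ has no non-zero map to any member of $\mathcal U$.

The module of fixed points $J^{N_1}$ has an injective resolution inside $\mathcal U$. Therefore, for all $i$,
\begin{equation}\label{vanish}
\mathrm{Hom}_\Gamma(H_i(N_1,Y),J)\cong\mathrm{Ext}^i_{k\Gamma}(Y,J^{N_1})=0 .
\end{equation}
The isomorphism comes from $\mathrm{Hom}_\Gamma(P_{N_1},J)=\mathrm{Hom}_\Gamma(P,J^{N_1})$, for a projective resolution $P$ of $Y$.

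Each lattice $L$ of $N_1$ is an orientable Poincar\'e duality group of dimension $h$ (see [3], VIII.10), and homology commutes with directed unions. So $H_{h+1}(N_1,-)=0$, and $H_h(N_1,X)$ is a direct limit of groups $H_h(L,X)\cong X^L$. It thus suffices to prove that $H_h(N_1,X)\ne0$.

An inclusion of lattices multiplies the fundamental class by the index, a unit of $k$. So $\omega=H_h(N_1,k)$ is free of rank one over $k$. Each element of $\Gamma$ acts on $\omega$ as the product of its determinants on the rationalized lower central factors of $N$. By (\ref{good}), this product is $1$ modulo $p$.

Put $U=X/Y\ne0$. Every image of $X$ in $J$ is finite and $p$-unipotent, so $U(N_1-1)^c=0$, and $U_0=U^{N_1}$ is non-zero. By the definition of $Y$, the module $U_0$ has a non-zero finite image in $J$, and hence maps onto $\mathbb F_p$. So does
\[
U_0\otimes_k\omega\cong H_h(N_1,U_0)\le H_h(N_1,U).
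\]
Thus $\mathrm{Hom}_\Gamma(H_h(N_1,U),J)\neq0$. Apply the exact functor $\mathrm{Hom}_\Gamma(-,J)$ to the exact sequence
\[
H_h(N_1,X)\to H_h(N_1,U)\to H_{h-1}(N_1,Y).
\]
By (\ref{vanish}), $H_h(N_1,X)\neq0$.
\end{proof}

\section{Proof of Proposition \ref{nonsing}}

Put $\Gamma=G/A$ and $N=\Gamma'$. We may replace $G$ by a subgroup of finite index containing $A$. So we assume that $\Gamma$ is torsion-free, that $N$ is nilpotent, and that no subgroup of finite index in $\Gamma$ has abelianization of larger torsion-free rank than $\Gamma/N$. The last condition gives
\begin{equation}\label{derived}
\Delta\le_f\Gamma\ \Longrightarrow\ \Delta'\le_fN .
\end{equation}

Call $\Delta\le_f\Gamma$ \emph{$p$-good} if the pair $(\Delta,N\cap\Delta)$ satisfies (\ref{good}). Every $\Delta_0\le_f\Gamma$ contains a $p$-good subgroup, namely its centralizer of $B/B'B^p$, where $B=N\cap\Delta_0$.

\begin{lemma}\label{lift}
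If $\Delta$ is $p$-good, the finite $p$-unipotent $\Delta$-module quotients of $A$ have bounded rank.
\end{lemma}

\begin{proof}
Write $\Delta=G_1/A$, and let $A/C$ be such a quotient. The group $G_1/C$ is residually finite, so $A/C$ embeds in a finite quotient $Q$ of it. All $p$-chief factors of $Q$ are central, so $Q$ has a normal $p$-complement. Hence $A/C$ embeds in a finite $p$-quotient of $G_1$, and $\mathcal A$ bounds its rank.
\end{proof}

Since $G$ is fg, $A$ is an image of the relation module of $\Gamma$ for some finite generating set. This relation module embeds in a fg free $\mathbb Z\Gamma$-module ([3], II.5). So $M=A\otimes k$ is a section of a fg $k\Gamma$-module. By Theorem \ref{chain} and Lemma \ref{hilbert}, $M$ is almost Noetherian over $k\Delta$, relative to $N\cap\Delta$, for every $\Delta\le_f\Gamma$.

Call a $k\Gamma$-module \emph{bounded} if there are $c\in\mathbb N$ and $N_0\le_fN$, normal in $\Gamma$, such that $(N_0-1)^c$ kills all its finite quotients.

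\medskip

\textbf{Step 1.} \emph{$M$ is bounded.}

Null modules are bounded, and so is an extension of one bounded module by another. The union of a chain of bounded submodules of $M$ is null modulo some member of the chain, and is therefore bounded. So $M$ has a maximal bounded submodule $M_0$, and $X=M/M_0$ has no non-zero bounded submodule.

Suppose $X\neq0$. Then $X$ is not bounded, so it has a non-zero finite quotient, which we may take to have prime exponent $p\notin\pi$. Choose a $p$-good $\Delta$ acting trivially on this quotient. By Lemma \ref{lift}, the inverse limit $\widehat X$ of the finite $p$-unipotent $\Delta$-quotients of $X$ is a fg $\mathbb Z_p$-module.

By the Lie--Kolchin--Mal'cev theorem, some $\Delta_1\vartriangleleft_f\Delta$ is triangularizable on $\widehat X\otimes\overline{\mathbb Q}_p$. We may assume that it also centralizes the finite torsion subgroup of $\widehat X$. Then $N_1=\Delta_1'$ acts nilpotently on $\widehat X$, and $N_1\le_fN$ by (\ref{derived}). Proposition \ref{fixed}, applied to $\Delta$, yields $0\neq v\in X$ fixed by a subgroup $L\le N$ with the same Hirsch length as $N$.

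There is a finite subnormal series from $L$ to $N$ with finite or quasicyclic factors. The product of the orders of the finite factors bounds the index of any finite-index subgroup of $N$ containing $L$. So all such subgroups contain $N^m$, for a fixed $m$. Being normal in $\Gamma$, the group $N^m$ then acts trivially on every finite quotient of $v\,k\Gamma$. Thus $v\,k\Gamma$ is bounded, a contradiction.

\medskip

Let $c$ and $N_0=Q/A$ witness that $M$ is bounded.

\medskip

\textbf{Step 2.} \emph{$B=Q/Q'$ has finite rank.}

Choose $G_1\le_fG$ containing $Q$, with $G_1/Q$ free abelian. Then $B$, written additively, is a fg $\mathbb Z(G_1/Q)$-module.

Suppose that $\overline B=B/pB$ is infinite for some prime $p$. Its support then has positive dimension, so there is a maximal ideal $\mathfrak m$ of $\mathbb F_p(G_1/Q)$ for which the finite modules $\overline B/\overline B\mathfrak m^j$ have unbounded order. Let $G_2/Q=(1+\mathfrak m)\cap(G_1/Q)$, so that $G_2\le_fG$. For each $j$, the group $G_2$ has a fg nilpotent quotient with torsion subgroup $\overline B/\overline B\mathfrak m^j$. These quotients are residually finite $p$-groups, contradicting $\mathcal A$.

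So $B/nB$ is finite for all $n$. The torsion subgroup $B_0$ has finite exponent $e$ because $B$ is Noetherian. It embeds in $B/eB$, and is therefore finite. By Hall's generic freeness lemma ([5], 7.1.6), $B/B_0$ has a free abelian subgroup $F$ whose quotient is periodic and involves only finitely many primes. For any other prime $p$, the group $F/pF\cong B/(B_0+pB)$ is finite. Hence $F$ has finite rank, and so does $B$.

\medskip

\textbf{Conclusion.} The group $Q/[A,{}_cQ]$ is nilpotent and its abelianization has finite rank, so it has finite rank ([5], 1.2.11). Every finite $G$-module quotient of $A$ of $\pi'$-order is a quotient of $M$, and by Step 1 it is a section of $Q/[A,{}_cQ]$. This proves Proposition \ref{nonsing}.

\section{Examples\label{exsec}}

Three known groups mark the limits of the results.

\medskip

\textbf{1.} Let $G=C_p\wr\mathbb Z$, a residually finite group of infinite rank. Its minimax quotients are virtually cyclic, so no prime is singular. As $G/G^n$ is an image of $C_p\wr C_n$, we have $i_p(n)\le np^n$, and $i_q(n)\le n$ for $q\ne p$. So Theorem \ref{subexp} fails if $o(n)$ is relaxed to $O(n)$ at a single prime.

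\medskip

\textbf{2.} The group $(C_p\wr\mathbb Z[1/p])\rtimes\mathbb Z$ of [10], Proposition 10.1 is fg and residually finite, of infinite upper rank, and all its virtually residually nilpotent quotients are minimax. It therefore satisfies $\mathcal A$. So case (b) of Theorem \ref{dich} cannot be omitted.

\medskip

\textbf{3.} Olshanskii and Osin [9] constructed infinite fg residually finite periodic groups all of whose finite quotients are soluble. Osin observed that these can have every upper $p$-rank finite, although their upper rank is infinite (see [15]). Their finite quotients then satisfy the bounds (\ref{local}). So solubility in Theorem \ref{main} cannot be weakened to solubility of the finite quotients, although this is possible under uniform PIG ([10], Corollary 1.4).

\bigskip

\begin{center}
{\Large References}
\end{center}

[1] C. J. B. Brookes, Modules over polycyclic groups, \emph{Proc. London Math. Soc.} (3) \textbf{57} (1988), 88--108.

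[2] C. J. B. Brookes and J. R. J. Groves, Some infinite soluble groups, their modules, and the arithmeticity of associated automorphism groups, \emph{J. Algebra} \textbf{283} (2005), 485--504.

[3] K. S. Brown, \emph{Cohomology of groups}, Springer, New York, 1982.

[4] J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd edn., CUP, Cambridge, 1999.

[5] J. C. Lennox and D. J. S. Robinson, \emph{The theory of infinite soluble groups}, Clarendon Press, Oxford, 2004.

[6] A. Lubotzky and D. Segal, \emph{Subgroup growth}, Birkh\"auser, Basel, 2003.

[7] A. Mann and D. Segal, Uniform finiteness conditions in residually finite groups, \emph{Proc. London Math. Soc.} (3) \textbf{61} (1990), 529--545.

[8] J. C. McConnell and J. C. Robson, \emph{Noncommutative Noetherian rings}, revised edn., AMS, Providence, 2001.

[9] A. Yu. Olshanskii and D. V. Osin, Large groups and their periodic quotients, \emph{Proc. AMS} \textbf{136} (2008), 753--759.

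[10] L. Pyber and D. Segal, Finitely generated groups with polynomial index growth, \emph{J. reine angew. Math.} \textbf{612} (2007), 173--211; arXiv:0711.0687.

[11] J. E. Roseblade, Applications of the Artin--Rees lemma to group rings, \emph{Symposia Math.} \textbf{17} (1976), 471--478.

[12] D. Segal, On modules of finite upper rank, \emph{Trans. AMS} \textbf{353} (2001), 391--410.

[13] D. Segal, On the group rings of abelian minimax groups, \emph{J. Algebra} \textbf{237} (2001), 64--94.

[14] D. Segal, On the finite images of infinite groups, pp. 542--563 in \emph{Groups: topological, combinatorial and arithmetic aspects}, CUP, Cambridge, 2004.

[15] D. Segal, On groups of finite upper rank, arXiv:2104.12281.

[16] A. V. Tushev, On primitive representations of minimax nilpotent groups, \emph{Math. Notes} \textbf{72} (2002), 117--128.

[17] A. V. Tushev, Primitive irreducible representations of finitely generated nilpotent groups, arXiv:2207.02471.

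[18] A. V. Tushev, Irreducible representations of certain nilpotent groups of finite rank, arXiv:2412.00398.

\end{document}
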